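\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}{Question}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\DD{\mathcal{D}}
\newcommand\UU{\mathcal{U}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Homeo{\operatorname{Homeo}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\eps{\varepsilon}

\title[Higman's theorem fails for circle diffeomorphisms]{The Higman embedding theorem fails for groups of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated simple group of $C^\infty$ circle diffeomorphisms that has solvable word problem and embeds in no finitely presented group of $C^r$ circle diffeomorphisms, for any $r>3/2$. Thus Higman's embedding theorem, which has an analogue for groups of homeomorphisms of the line, has none for groups of smooth diffeomorphisms of the circle. The obstruction is that the Godbillon--Vey class of every overgroup has periods with unbounded denominators. We also show that no finitely presented group of $C^r$ circle diffeomorphisms contains a copy of every finitely presented group of real analytic circle diffeomorphisms.
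\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $S^1=\R/\Z$. We write $\DD$ for any one of the groups
\[
\Diff_+^{1+\alpha}(S^1)\quad(1/2<\alpha<1)\qquad\text{or}\qquad\Diff_+^{1+\mathrm{bv}}(S^1).
\]
These consist of the orientation--preserving $C^1$ diffeomorphisms whose derivative is $\alpha$--H\"older or of bounded variation, respectively. For every $r>3/2$, the group $\Diff^r_+(S^1)$ lies in one of them. Our starting point is a fundamental theorem of combinatorial group theory:

\begin{thm}[Higman~\cite{Higman}]\label{t:higman}
Every finitely generated, recursively presented group embeds in a finitely presented group.
\end{thm}

Given a transformation group, one asks whether Theorem~\ref{t:higman} holds within the class of its subgroups. Bludov and Glass~\cite{BG} proved such an analogue for left--orderable groups, that is, for groups of orientation--preserving homeomorphisms of the line. To our knowledge, the problem has remained undecided for groups of diffeomorphisms. We settle it in the negative for the circle, in every regularity $3/2<r\le\infty$.

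\begin{thm}\label{t:main}
There is a finitely generated simple group $G\le\Diff_+^\infty(S^1)$ with solvable word problem and with the following property. If $H$ is a group containing $G$ and $H_2(H;\Z)$ is finitely generated, then every homomorphism $H\to\DD$ is trivial on $G$.
\end{thm}

Here $H$ is an abstract group, and its action is not required to extend the given action of $G$. Finitely presented groups are of type $FP_2$, and groups of type $FP_2$ have finitely generated second homology. We obtain:

\begin{cor}\label{c:main}
Let $M$ be a compact one--manifold and let $r>3/2$. No subgroup of $\Diff^r(M)$ of type $FP_2$, and in particular no finitely presented subgroup, contains an isomorphic copy of $G$.
\end{cor}

A well--known consequence of Theorem~\ref{t:higman} is the existence of a \emph{universal} finitely presented group, which contains a copy of every finitely presented group. This also fails on the circle, even in the real analytic category.

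\begin{thm}\label{t:universal}
There are finitely presented groups $\Gamma_1,\Gamma_2,\ldots\le\Diff_+^\omega(S^1)$ such that each subgroup of $\DD$ with finitely generated second homology contains copies of only finitely many of them. Hence, for $3/2<r\le\infty$ and for $r=\omega$, no finitely presented subgroup of $\Diff_+^r(S^1)$ contains copies of all the others.
\end{thm}

Both theorems rest on one algebraic restriction on smooth actions. For a subring $K\subseteq\R$ containing $1/6$, let $B(K)\le\SL_2(K)$ be the group generated by the elementary matrices, and let $A(K)=B(K)/\{\pm I\}$.

\begin{thm}\label{t:core}
Let $H$ be a group with $H_2(H;\Z)$ finitely generated, and let $\phi\colon H\to\DD$ be a homomorphism. Then there is an integer $N\ge1$ with the following property. If $A,B\le H$ are isomorphic to $A(K)$ and $B(K)$ for some $K$, and if $\phi$ is injective on each of them, then the order of every torsion element of $A\cap B$ divides $N$.
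\end{thm}

The proof of Theorem~\ref{t:core} has two parts. In Section~\ref{s:rigid} we show that $A(K)$ can act faithfully only by projective maps, and $B(K)$ only by lifts of projective maps to the double cover, up to conjugacy in $\DD$. In Section~\ref{s:period} we show that a torsion element shared by two such actions puts a denominator into the periods of the Godbillon--Vey class.

The group $G$ is supplied by the next proposition, which is proved in Sections~\ref{s:group} and~\ref{s:word}. Put
\[
\lambda_n=2\cos(\pi/2^n),\qquad K_n=\Z[1/6,\lambda_n]\qquad(n\ge1).
\]

\begin{prop}\label{p:group}
There is a finitely generated simple group $G\le\Diff_+^\infty(S^1)$ with solvable word problem which contains, for each $n$, copies of $A(K_n)$ and $B(K_n)$ sharing an element of order $2^n$.
\end{prop}

Theorem~\ref{t:universal} is proved in the final section.

\subsection{Notes and references}

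\subsubsection{Embedding theorems}
Leary~\cite{Leary} proved that every countable group embeds in a group of type $FP_2$. The Boone--Higman conjecture, a proof of which has been announced in~\cite{BH}, asserts that every finitely generated group with solvable word problem embeds in a finitely presented simple group. By Corollary~\ref{c:main}, both statements are false inside $\Diff^r(S^1)$ for $3/2<r\le\infty$. Torsion of unbounded order is not by itself an obstruction: Thompson's group $T$ is finitely presented, contains every finite cyclic group, and acts smoothly on the circle by a theorem of Ghys and Sergiescu~\cite{GS}.

\subsubsection{Differentiable rigidity}
Kim and Koberda~\cite{KK} showed that finitely generated subgroups distinguish the groups $\Diff_+^r(S^1)$ from one another. Mann and Wolff~\cite{MW} gave another proof by constructing finitely generated groups all of whose faithful $C^{1+\alpha}$ actions are conjugate in class $C^{1+\alpha}$. Section~\ref{s:rigid} follows their scheme for the group $\PSL_2(\Z[1/6])$. Torsion determines the circular order, as in Calegari's work~\cite{Calegari}. A Baumslag--Solitar relation determines a multiplier, as discovered by Bonatti, Monteverde, Navas and Rivas~\cite{BMNR}. A second homothety then makes the conjugacy differentiable, as in~\cite{MW}. We include a direct proof which covers both kinds of regularity.

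\subsubsection{The Godbillon--Vey class and lower regularity}
The idea of comparing $\PSL_2(\R)$ with a finite cover along their common rotation subgroup comes from Thurston's work on the variation of the Godbillon--Vey invariant; see~\cite{Thurston,Bott}. The extension of this invariant to regularity above $3/2$ is due to Hurder and Katok~\cite{HK}; see also~\cite{Tsuboi92}. In class $C^1$ no such invariant exists, by a theorem of Tsuboi~\cite{Tsuboi89}. Our method therefore leaves the following open.

\begin{que}
Does Higman's theorem hold for subgroups of $\Diff_+^r(S^1)$ when $0\le r\le3/2$?
\end{que}

\subsubsection{The interval and the analytic category}
An action on an interval can be placed next to its mirror image, and the two Godbillon--Vey classes then cancel. So our argument does not apply to the interval. Also, the finite generation of $G$ depends on diffeomorphisms which are the identity on an arc.

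\begin{que}
Does Higman's theorem hold for finitely generated subgroups of $\Diff_+^\infty([0,1])$, or of $\Diff_+^\omega(S^1)$?
\end{que}

\section{Projective groups inside a finitely generated group}\label{s:group}

We identify $S^1$ with $\R\cup\{\infty\}$ by $x=\tan\pi\theta$. Let $P_1=\PSL_2(\R)$ act projectively, and let $R_a$ denote the rotation $\theta\mapsto\theta+a$. Let $P_2$ be the group of all lifts of elements of $P_1$ through the double cover $q(\theta)=2\theta$. Thus $P_2$ is $\SL_2(\R)$ acting on the circle of rays in $\R^2$, and $-I$ acts as $R_{1/2}$. We regard $A(K)$ as a subgroup of $P_1$, and $B(K)\le P_2$ as the group of all its lifts. We write
\[
\tau_t(x)=x+t,\qquad d_s(x)=sx,\qquad \iota(x)=-1/x.
\]
Note that $\iota=R_{1/2}$.

The group $A(K)$ is generated by $\iota$ and the $\tau_t$ with $t\in K$. Both $A(K)$ and $B(K)$ are perfect, because $3$ is a unit and conjugation by $\operatorname{diag}(2,1/2)^{\pm1}$ raises an elementary matrix to its fourth power. As $\Z[1/6]$ is Euclidean, the group
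\[
\Lambda=A(\Z[1/6])
\]
equals $\PSL_2(\Z[1/6])$. It is dense in $P_1$, and it is generated by $\iota,\tau_1,d_4,d_9$. The stabilizer of $\infty$ in $\Lambda$ consists of the maps $\tau_td_s$ with $t\in\Z[1/6]$ and $s$ in the dense subgroup $\Delta=\{4^i9^j\}$ of $\R_{>0}$.

\begin{lem}\label{l:ring}
For each $n\geq 1$, the following hold.
\begin{enumerate}
\item $\lambda_{n+1}^2=2+\lambda_n$ and $K_{n+1}=K_n+\lambda_{n+1}K_n$.
\item $d_s\in A(K_n)$ for $s=\lambda_{n+1}^4$.
\item $R_{2^{-n}}\in A(K_n)\cap B(K_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the half--angle formula. We have $4-\lambda_1^2=4$, and $4-\lambda_{n+1}^2=2-\lambda_n$ divides $4-\lambda_n^2$. By induction, $4-\lambda_n^2$ is a unit of $K_n$, and hence so is $u=2+\lambda_n$.

A matrix in $\SL_2(K_n)$ with an invertible off--diagonal entry is a product of three elementary matrices. Since $\operatorname{diag}(u,u^{-1})$ is a product of two such matrices, we get (2).

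The number $2\sin(\pi/2^n)=2\cos((2^{n-1}-1)\pi/2^n)$ is an integer polynomial in $\lambda_n$. Its square is $4-\lambda_n^2$, so it is a unit of $K_n$. Thus the rotation matrix of angle $\pi/2^n$ is a product of elementary matrices over $K_n$, and $R_{2^{-n}}\in A(K_n)$. Finally, $R_{2^{-n}}$ is a lift of its own square, so it lies in $B(K_n)$.
\end{proof}

Call a homeomorphism of $S^1$ \emph{small} if it is the identity on some nonempty open arc. For $\Gamma\le\Homeo_+(S^1)$ and an open arc $I$, let $\Gamma_I$ be the group of elements of $\Gamma$ whose closed support lies in $I$. Let $\widehat\Gamma$ be the group of homeomorphisms of $S^1$ which agree near each point with some element of $\Gamma$. The arguments in the next lemma are of a standard kind; compare Epstein~\cite{Epstein}.

\begin{lem}\label{l:small}
Suppose that $\Lambda\le\Gamma\le\Homeo_+(S^1)$ and that $\Gamma$ is generated by small elements.
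\begin{enumerate}
\item For each cover $\mathcal V$ of $S^1$ by open arcs, the groups $\Gamma_V$ with $V\in\mathcal V$ generate $\Gamma$.
\item $[\widehat\Gamma,\widehat\Gamma]\le\Gamma$.
\item $[\Gamma,\Gamma]$ is simple.
\item If $\Gamma$ is finitely generated, then so is $[\Gamma,\Gamma]$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Lambda$ is dense in $P_1$, it can carry any proper closed arc into any nonempty open arc. For the same reason, given an open arc $I$ and $x\in I$, every nontrivial small element of $\Gamma$ has a $\Lambda$--conjugate in $\Gamma_I$ which moves $x$.

(1) Let $N$ be the group generated by the $\Gamma_V$. For each open arc $I$, the group $N\cap\Gamma_I$ has no global fixed point in $I$, so its orbits in $I$ accumulate at both ends. Let $J$ be a proper closed arc, let $v$ be an interior point of $J$, and let $y\notin J$. Using the two arcs of $S^1\setminus\{v,y\}$, we can push both endpoints of $J$ toward $v$ by elements of $N$. So $N$ carries $J$ into a member of $\mathcal V$. It follows that every small element of $\Gamma$ lies in $N$.

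(2) Let $g\in\widehat\Gamma$, and cover $S^1$ by open arcs $V$ on which $g$ agrees with elements $g_V\in\Gamma$. Conjugation by $g$ and by $g_V$ agree on $\Gamma_V$. By (1), the group $\Gamma$ is normal in $\widehat\Gamma$. The coset of $g$ contains the small element $g_V^{-1}g$ and all its $\Lambda$--conjugates. Hence any two cosets have representatives with disjoint supports, and $\widehat\Gamma/\Gamma$ is abelian.

(3) Let $N$ be a nontrivial normal subgroup of $[\Gamma,\Gamma]$, and choose $n\in N$ and an open arc $I$ with $nI\cap I=\varnothing$. If $f,g\in[\Gamma,\Gamma]$ are supported in $I$, then $nfn^{-1}$ commutes with $g$, so $[f,g]\in N$. Since $\Lambda\le[\Gamma,\Gamma]$, the same holds with any proper closed arc in place of $I$.

Now let $f,g\in\Gamma$ be supported in a proper closed arc $J$. Choose $\Lambda$--conjugates $f_1,g_1$ of $f,g$ supported in closed arcs disjoint from each other and from $J$. Then $[f,g]=[ff_1^{-1},gg_1^{-1}]\in N$. Such commutators generate a normal subgroup of $\Gamma$. The quotient is abelian by (1), applied to arcs of length less than $1/2$. So $N=[\Gamma,\Gamma]$.

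(4) Let $s_1,\ldots,s_k$ be small generators. Choose disjoint open arcs $I_1,\ldots,I_r$ such that each $s_i$ is the identity on at least two of them. Choose conjugates $s_{ij}\in\Gamma_{I_j}$ of $s_i$, all with pairwise disjoint supports. Let $L\le[\Gamma,\Gamma]$ be generated by the elements $s_is_{ij}^{-1}$. Note that $L$ contains each $s_{ij}s_{il}^{-1}$.

Given a generator $t=s_is_{ij}^{-1}$, pick $l\ne j$ such that $s_i$ is the identity on $I_l$. Every $s_{ml}$ commutes with $t$. So conjugating $t$ by $s_{m1}^{\pm1}$ has the same effect as conjugating it by $(s_{m1}s_{ml}^{-1})^{\pm1}\in L$. Since $L$ and the commuting elements $s_{m1}$ generate $\Gamma$, the group $L$ is normal with abelian quotient. Thus $L=[\Gamma,\Gamma]$.
\end{proof}

Let $\sigma$ be a $C^\infty$ diffeomorphism of $\R$ such that
\begin{equation}\label{e:sigma}
\sigma(x)=\begin{cases}x&\text{if }x\notin(0,40),\\ x^2&\text{if }x\in[1,5],\\ x+1&\text{if }x\in[30,31].\end{cases}
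\end{equation}
We view $\sigma$ as a circle diffeomorphism fixing $\infty$, and we put $G_0=\langle\Lambda,\sigma\rangle$. The small elements of $G_0$ generate a normal subgroup containing $\sigma$ and $\sigma^{-1}\tau_1$. Since $\tau_1$ normally generates $\Lambda$, this subgroup is all of $G_0$. So Lemma~\ref{l:small} applies to $G_0$.

The quadratic piece of $\sigma$ lets us extract square roots.

\begin{lem}\label{l:root}
If $1<s<5$ and $d_{s^2}\in\widehat G_0$, then $d_s\in\widehat G_0$.
\end{lem}

\begin{proof}
Let $\Omega(g)$ be the open set of points near which $g$ agrees with an element of $G_0$. On $(1,5/s)$ we have $d_s=\sigma^{-1}d_{s^2}\sigma$, so this interval lies in $\Omega(d_s)$. As $d_s$ commutes with $d_r\in\Lambda$ for all $r\in\Delta$, we get $(0,\infty)\subseteq\Omega(d_s)$. The relation $\iota d_s\iota^{-1}=d_s^{-1}$ gives
\begin{equation}\label{e:flip}
\iota\,\Omega(d_s)=d_s\,\Omega(d_s),
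\end{equation}
and so $(-\infty,0)\subseteq\Omega(d_s)$.

Next, $\tau_s=d_s\tau_1d_s^{-1}$ shows that $(0,\infty)\subseteq\Omega(\tau_s)$. Since $\tau_s$ commutes with $\tau_1$, we have $\R\subseteq\Omega(\tau_s)$. Now $d_s=\tau_s^{-1}d_s\tau_1$ shows that $0\in\Omega(d_s)$, and \eqref{e:flip} gives $\infty\in\Omega(d_s)$.
\end{proof}

\begin{lem}\label{l:contain}
We have $A(K_n)\le G_0$ for every $n$.
\end{lem}

\begin{proof}
We use induction, starting from $A(K_1)=\Lambda$. Suppose $A(K_n)\le G_0$. By Lemma~\ref{l:ring}(2) and two applications of Lemma~\ref{l:root}, we have $d_{\lambda_{n+1}}\in\widehat G_0$. Hence $\tau_t\in\widehat G_0$ for all $t\in K_n+\lambda_{n+1}K_n=K_{n+1}$, and so $A(K_{n+1})\le\widehat G_0$. This group is perfect, so it lies in $G_0$ by Lemma~\ref{l:small}(2).
\end{proof}

Let $G_1$ be generated by $G_0$ and all lifts of elements of $G_0$ through $q$. A small element has a small lift, and its two lifts differ by $R_{1/2}\in G_0$. So $G_1$ is generated by finitely many small elements. We define
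\[
G=[G_1,G_1].
\]
By Lemma~\ref{l:small}, this group is finitely generated and simple. By Lemma~\ref{l:contain}, it contains the perfect groups $A(K_n)$ and $B(K_n)$, and these share the element $R_{2^{-n}}$. To prove Proposition~\ref{p:group}, it remains to choose $\sigma$ so that $G_1$ has solvable word problem.

\section{The word problem}\label{s:word}

In finite regularity one could take $\sigma$ piecewise polynomial and apply Tarski's theorem~\cite{Tarski} that the first--order theory of the ordered field $\R$ is decidable. We will obtain a $C^\infty$ map as a limit of piecewise polynomial ones, deciding one word at each step.

The group $G_1$ is generated by $\sigma$, its small lift $\hat\sigma$, and finitely many elements of $\Lambda$ and $B(\Z[1/6])$. Let $w$ be a word of length $L$ in these generators. If $f$ is a homeomorphism of $\R$ which is the identity outside $(0,40)$, let $w(f)$ be the circle homeomorphism obtained by substituting $f$ and its small lift for $\sigma$ and $\hat\sigma$. We record three properties.
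\begin{enumerate}
\item[(W1)] The map $w(f)$ depends continuously on $f$ in the uniform topology.
\item[(W2)] Given $f$ and $z\in S^1$, there are $L$ points of $\R$ such that $w(f_1)z=w(f)z$ whenever $f_1$ agrees with $f$ at these points.
\item[(W3)] If $f$ ranges over a semialgebraic family defined over $\Q$, one can effectively write a first--order formula in $z$ and the parameters which expresses $w(f)z\ne z$.
\end{enumerate}
For (W3), regard $S^1$ as the unit circle in $\R^2$. The coordinate $x$, the map $q$, and the elements of $\Lambda$ and $B(\Z[1/6])$ are then semialgebraic over $\Q$.

Let $F=[0,1]\cup[5,30]\cup[31,40]$. Let $X_k$ be the Banach space of $C^k$ functions $\eta\colon\R\to\R$ which vanish off $F$ and have $\eta^{(k)}$ absolutely continuous, with the norm
\[
\|\eta\|_k=40^k\int|\eta^{(k+1)}|.
\]
For $j\le k$ we have $\sup|\eta^{(j)}|\le\|\eta\|_j\le\|\eta\|_k$. Let $Q_k$ be the countable set of $C^k$ functions which satisfy \eqref{e:sigma} and are polynomials with rational coefficients on each component of $F$. By Hermite interpolation and Weierstrass approximation, $Q_{k+1}$ is dense in the affine space $Q_k+X_k$.

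For $k\ge2$, a \emph{$k$--spline with $N$ knots} will mean a function
\[
\eta(x)=\sum_{j=1}^Nc_j\,\frac{(x-t_j)_+^k}{k!},\qquad c_j\in\R,\quad t_j\in F,
\]
which vanishes off $F$. Here $y_+=\max(y,0)$. Its \emph{mass} is $40^k\sum_j|c_j|$, and the mass bounds both $|\eta|$ and $|\eta'|$. For fixed $k$ and $N$, these splines form a semialgebraic family over $\Q$.

\begin{lem}\label{l:spline}
Let $k\geq 2$.
\begin{enumerate}
\item Given $\eta\in X_k$ and $y_1,\ldots,y_L\in\R$, there is a $k$--spline with $L+3k+4$ knots and mass at most $\|\eta\|_k$ which agrees with $\eta$ at each $y_i$.
\item A $k$--spline of mass less than $\eps$ is a uniform limit of elements of $X_k$ of norm less than $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v\colon F\to\R^{L+3k+3}$ have as coordinates the functions $(y_i-t)_+^k/k!$ and the functions $t^j\mathbf 1_J(t)$, where $0\le j\le k$ and $J$ is a component of $F$. Taylor's formula and integration by parts give
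\[
\int_Fv(t)\,\eta^{(k+1)}(t)\,dt=(\eta(y_1),\ldots,\eta(y_L),0,\ldots,0).
\]
This vector is $\int|\eta^{(k+1)}|$ times a point in the convex hull of the compact set $v(F)\cup-v(F)$. By Carath\'eodory's theorem, it equals a sum $\sum c_jv(t_j)$ of $L+3k+4$ terms with $\sum|c_j|\le\int|\eta^{(k+1)}|$. The corresponding function has the required values. It vanishes off $F$ because the last $3k+3$ coordinates are zero.

(2) On each component of $F$, compress the spline slightly toward the midpoint by an affine change of variable. Then convolve with a narrow smooth probability density. The first operation multiplies the mass by a factor close to $1$, and the second produces an element of $X_k$ whose norm is at most the new mass.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:group}]
Enumerate the words effectively as $w_2,w_3,\ldots$, and let $L_k$ be the length of $w_k$. We describe an algorithm which produces $\sigma_k\in Q_k$ and rational numbers $\eps_k$ such that
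\begin{equation}\label{e:nest}
0<\eps_k<\inf\sigma_k'\qquad\text{and}\qquad\|\sigma_{k+1}-\sigma_k\|_k+2\eps_{k+1}<\eps_k.
\end{equation}
These conditions are decidable, since they compare explicitly given real algebraic numbers. They imply that the balls
\[
\UU_k=\{\sigma_k+\eta:\eta\in X_k,\ \|\eta\|_k<\eps_k\}
\]
are nested and consist of diffeomorphisms. Adding a $k$--spline of mass less than $\eps_k$ to $\sigma_k$ also gives a diffeomorphism.

Start with any admissible pair $(\sigma_2,\eps_2)$. Given $(\sigma_k,\eps_k)$, use (W3) and Tarski's theorem to decide whether
\begin{equation}\label{e:test}
\begin{gathered}
w_k(\sigma_k+\eta)\ne1\text{ for some $k$--spline $\eta$}\\
\text{with $L_k+3k+4$ knots and mass less than $\eps_k$.}
\end{gathered}
\end{equation}

If \eqref{e:test} fails, then $w_k(f)=1$ for all $f\in\UU_k$, by (W2) and Lemma~\ref{l:spline}(1). We then take the first pair $(\sigma_{k+1},\eps_{k+1})$, in a fixed enumeration, for which \eqref{e:nest} continues to hold.

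If \eqref{e:test} holds, then $w_k(f)\ne1$ for some $f\in Q_{k+1}\cap\UU_k$, by (W1), Lemma~\ref{l:spline}(2) and density. We then search for a pair which in addition satisfies the following first--order condition: some point $z\in S^1$ is moved by $w_k(\sigma_{k+1}+\eta)$ for every $(k+1)$--spline $\eta$ with $L_k+3k+7$ knots and mass less than $\eps_{k+1}$. The search ends, since $\sigma_{k+1}=f$ and any sufficiently small $\eps_{k+1}$ will do. By (W2) and Lemma~\ref{l:spline}(1), the word $w_k$ is then nontrivial at every element of $\UU_{k+1}$.

By \eqref{e:nest}, the sequence $(\sigma_j)$ converges in every norm $\|\cdot\|_k$, and its limit $\sigma$ lies in every $\UU_k$. So $\sigma$ is a $C^\infty$ diffeomorphism satisfying \eqref{e:sigma}. Moreover, $w_k(\sigma)\ne1$ exactly when \eqref{e:test} holds. This solves the word problem in $G_1$, and hence in its finitely generated subgroup $G$.
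\end{proof}

\section{Rigidity of projective groups}\label{s:rigid}

In this section, a map is called \emph{regular} if it locally has the regularity which defines $\DD$.

\begin{prop}\label{p:rigid}
Every injective homomorphism $\phi\colon\Lambda\to\DD$ is conjugate to the projective action by a regular diffeomorphism, which may reverse orientation.
\end{prop}

\begin{proof}
\emph{Step 1: the circular order.}
Let $0\ne t\in\Z[1/6]$. The map $\phi(\tau_t)$ is conjugate to its fourth and ninth powers. So its rotation number is zero and it has a fixed point. A circle homeomorphism which preserves orientation and has a fixed point has the same fixed set as its nonzero powers. Hence $X=\Fix\phi(\tau_t)$ does not depend on $t$. It follows that $X$ and $\phi(\iota)X$ are invariant under $\phi(d_s)$ for all $s\in\Delta$.

For $p\in X$, define $\xi\colon\Q\cup\{\infty\}\to S^1$ by
\[
\xi(\gamma\infty)=\phi(\gamma)p\qquad(\gamma\in\PSL_2(\Z)).
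\]
The map $\rho(x)=1/(1-x)$ has order three and sends $0\mapsto1\mapsto\infty$. After conjugating $\phi$ by a reflection if necessary, we may assume that $\phi(\rho)$ has rotation number $1/3$. Then $(\xi(0),\xi(1),\xi(\infty))$ is positively ordered, for every choice of $p$. By equivariance, $\xi$ preserves the circular order on each triangle of the Farey tessellation. This tessellation is built by attaching triangles one at a time, each new vertex lying between two consecutive old ones. By induction, $\xi$ is injective and preserves the circular order. We write $\xi[u,v]$ for the positively oriented closed arc from $\xi(u)$ to $\xi(v)$.

The set $O=\bigcup_{n\in\Z}\xi[n,n+1]$ is a component of $S^1\setminus X$. Since $X\subseteq\xi[1,-1]$, we have $\phi(\iota)X\subseteq\xi[-1,1]\subseteq O$. Thus $O$ is the component of $S^1\setminus X$ which contains $\phi(\iota)X$. In particular, it is independent of $p$ and invariant under each $\phi(d_s)$.

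From now on, let $p$ be the right endpoint of $O$. It is fixed by the image of the whole stabilizer of $\infty$ in $\Lambda$, so $\xi$ is $\Lambda$--equivariant. Also, the arcs $\xi[n,\infty]$ shrink to $p$ as $n\to+\infty$.

\emph{Step 2: the multiplier.}
Put $a=\phi(d_4)$, $b=\phi(\tau_1)$ and $\mu=a'(p)$. From $aba^{-1}=b^4$ we get $b'(p)=1$. So the lengths $L(m)=|\xi[m,m+1]|$ satisfy $L(m+1)/L(m)\to1$ as $m\to+\infty$. Since $a$ maps $\xi[m,m+1]$ onto $\xi[4m,4m+4]$, we obtain $L(4m)/L(m)\to\mu/4$. Therefore
\[
L(4^n)^{1/n}\to\mu/4.
\]
Let $J_n=\xi[1,1+4^{-n}]$. Then $a^nJ_n=\xi[4^n,4^n+1]$, and $a^iJ_n\subseteq\xi[4^i,\infty]$ for all $i\ge0$. The chain rule and the continuity of $a'$ at $p$ give $(L(4^n)/|J_n|)^{1/n}\to\mu$. Hence $|J_n|^{1/n}\to1/4$.

Put $f=a^{-1}$ and $o=\xi(0)$. Since $f^n\xi[0,1]=b^{-1}J_n$, we conclude that
\begin{equation}\label{e:decay}
|f^n\xi[0,1]|^{1/n}\to1/4,\qquad\text{and hence}\qquad f'(o)=1/4.
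\end{equation}

\emph{Step 3: linearization.}
Let $W$ be the open arc from $o$ to $p$, and fix $x_0\in W$. Any compact arc $J\subseteq W$ lies in some $\xi[4^{-k},4^k]$. So the arcs $f^nJ$ have bounded overlap, and $|f^nJ|=O(2^{-n})$ by \eqref{e:decay}. Consider
\[
u(x)=\sum_{i\ge0}\bigl(\log f'(f^ix)-\log f'(f^ix_0)\bigr)
\]
on such an arc $J$ containing $x_0$.

If $f'$ has bounded variation, then the variations of the terms on $J$ are summable. So $u$ is continuous and has bounded variation on $J$. If $f'$ is $\alpha$--H\"older, then the $i$th term is $O(2^{-i\alpha})$ on $J$. So the maps $f^n$ have uniformly bounded distortion on $J$, and $(f^n)'=O(2^{-n})$ there. The $\alpha$--H\"older seminorm of the $i$th term is then $O(2^{-i\alpha})$ as well, and $u$ is $\alpha$--H\"older on $J$.

In both cases, a primitive $\ell$ of $e^u$ is a regular diffeomorphism from $W$ onto an interval, and
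\[
\ell'(x)=\lim_{n\to\infty}(f^n)'(x)/(f^n)'(x_0).
\]
Let $g=\phi(d_s)$ with $s\in\Delta$. Differentiating $f^ng=gf^n$ and passing to the limit gives $(\ell\circ g)'=g'(o)\,\ell'$. In particular, we can add a constant to $\ell$ so that $\ell\circ f=\ell/4$. As $f$ moves each point of $W$ toward $o$, we then have $\ell(W)=(0,\infty)$. Rescale $\ell$ so that $\ell(\xi(1))=1$.

The affine map $\ell g\ell^{-1}$ commutes with $x\mapsto x/4$, so $\ell\circ g=g'(o)\,\ell$. Therefore $s\mapsto\ell(\xi(s))=\phi(d_s)'(o)$ is an increasing homomorphism $\Delta\to\R_{>0}$. It sends $4$ to $4$, so it is the inclusion. By monotonicity and the density of $\Delta$, the map $\xi$ agrees with $\ell^{-1}$ on all positive rationals.

The $\Lambda$--translates of $(0,\infty)$ cover the circle. By equivariance, $\xi$ extends to a regular local diffeomorphism of $S^1$. The extension has degree one, because it preserves the circular order on a dense set. It is the required conjugacy.
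\end{proof}

\begin{cor}\label{c:rigid}
Let $K\subseteq\R$ be a subring containing $1/6$. The image of an injective homomorphism $A(K)\to\DD$ is conjugate in $\DD$ to a subgroup of $P_1$. The image of an injective homomorphism $B(K)\to\DD$ is conjugate in $\DD$ to a subgroup of $P_2$.
\end{cor}

\begin{proof}
Let $\phi\colon A(K)\to\DD$ be injective. After conjugating as in Proposition~\ref{p:rigid}, we may assume that $\phi$ is the identity on $\Lambda$. For $t\in K$, the map $\phi(\tau_t)$ commutes with a dense group of translations, and so it is a translation. Hence $\phi(A(K))\le P_1$. Since $x\mapsto-x$ normalizes $P_1$, a conjugacy into $P_1$ can be chosen to preserve orientation.

Now let $\phi\colon B(K)\to\DD$ be injective. The involution $\phi(-I)$ has a lift $z\colon\R\to\R$ with $z^2(\theta)=\theta+1$. The map $(\mathrm{id}+z)/2$ descends to an element of $\DD$ which conjugates $\phi(-I)$ to $R_{1/2}$. After this conjugation, $\phi$ descends through $q$ to an injective homomorphism $A(K)\to\DD$. Conjugate the image of the latter into $P_1$, and lift the conjugacy through $q$.
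\end{proof}

\section{The Period Lemma}\label{s:period}

All cohomology below is that of discrete groups with trivial coefficients. Choose a lift $\tilde f\colon\R\to\R$ of each $f\in\DD$. The integer cocycle $\epsilon$ defined by
\[
\tilde f\tilde g=\widetilde{fg}+\epsilon(f,g)
\]
represents the Euler class $e\in H^2(\DD;\R)$. The Godbillon--Vey class is represented by the Bott--Thurston cocycle
\[
\beta(f,g)=\int_{S^1}(\log f')\circ g\;\,d\log g',
\]
where derivatives are taken with respect to $\theta$. This is a Riemann--Stieltjes integral. In the H\"older case it exists by Young's theorem~\cite{Young}, and this is the only place where we need $\alpha>1/2$. The cocycle identity follows from the chain rule and the invariance of the integral under changes of variable.

\begin{lem}\label{l:kappa}
There is a class $\kappa\in H^2(\DD;\R)$ which restricts to $0$ on $P_1$ and to $e$ on $P_2$.
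\end{lem}

\begin{proof}
It is classical that $[\beta]=c\,e$ on $P_1$ for a constant $c\ne0$; see~\cite{Bott}. We recall the reason. Let $P_1$ act on the unit disc, whose boundary is parametrized by $z=e^{2\pi i\theta}$. For $f,g\in P_1$, put $a=g^{-1}(0)$ and $b=(fg)^{-1}(0)$. Up to an additive constant, $\log g'$ equals $2\operatorname{Re}\sum_{n\ge1}(\bar az)^n/n$. Termwise integration gives
\[
\beta(f,g)=\int_{S^1}\log(fg)'\,d\log g'=4\pi\arg(1-\bar ab).
\]
Up to a fixed sign, this is $2\pi$ times the signed area of the hyperbolic triangle with vertices $0,a,b$. The area cocycle represents $\pm2\pi e$, so $c=\pm4\pi^2$.

Let $\varpi\colon P_2\to P_1$ be the projection. For $g\in P_2$ we have $\log g'=(\log\varpi(g)')\circ q$. As $q$ has degree two, $\beta=2\varpi^*\beta$ on $P_2$. Moreover, $\theta\mapsto2\tilde g(\theta/2)$ is a lift of $\varpi(g)$ to $\R$, so $\varpi^*e=2e$. Hence $[\beta]=4c\,e$ on $P_2$. We set
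\[
\kappa=\tfrac13\bigl([\beta]/c-e\bigr).\qedhere
\]
\end{proof}

For a homomorphism $\phi\colon H\to\DD$, define the \emph{period group}
\[
V(\phi)=\Z+\bigl\langle\phi^*\kappa,\,H_2(H;\Z)\bigr\rangle\le\R.
\]

\begin{lem}[Period Lemma]\label{l:period}
Let $\phi\colon H\to\DD$ be a homomorphism. Let $A,B\le H$ be perfect subgroups such that $\phi(A)$ is conjugate in $\DD$ into $P_1$ and $\phi(B)$ is conjugate in $\DD$ into $P_2$. If $t\in A\cap B$, and if $t$ and $\phi(t)$ both have finite order $m$, then $1/m\in V(\phi)$.
\end{lem}

The two conjugating maps need not be related in any way.

\begin{proof}
Put $V=V(\phi)$, and let $k$ be a real cocycle representing $\phi^*\kappa$. The group $\R/V$ is divisible, so
\[
H^2(H;\R/V)=\operatorname{Hom}(H_2(H;\Z),\R/V).
\]
By the definition of $V$, the reduction of $k$ modulo $V$ is therefore a coboundary $\delta\psi$, for some $\psi\colon H\to\R/V$.

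Inner automorphisms act trivially on $H^2(\DD;\R)$. So Lemma~\ref{l:kappa} provides functions $u\colon A\to\R$ and $v\colon B\to\R$ with
\[
k=\delta u\ \text{ on }A,\qquad k=\phi^*\epsilon+\delta v\ \text{ on }B.
\]
Since $\epsilon$ takes values in $\Z\le V$, the functions $\psi-u$ and $\psi-v$ are homomorphisms from $A$ and $B$ to $\R/V$. They vanish, because $A$ and $B$ are perfect. Hence $u(t)-v(t)\in V$.

On the cyclic group $\langle t\rangle$ we have $\phi^*\epsilon=\delta(u-v)$. Summing this identity over the pairs $(t,t^j)$ with $0\le j<m$ gives
\[
m\bigl(u(t)-v(t)\bigr)=\sum_{j=0}^{m-1}\epsilon\bigl(\phi(t),\phi(t)^j\bigr).
\]
Call the integer on the right $n$. The $m$th power of the chosen lift of $\phi(t)$ is the translation by $n$, so $\phi(t)$ has rotation number $n/m$. As $\phi(t)$ has order exactly $m$, the integers $n$ and $m$ are coprime. Since $V$ contains $n/m$ and $1$, it contains $1/m$.
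\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:core}]
The abelian group $V(\phi)/\Z$ is finitely generated. Let $N$ be the order of its torsion subgroup. Let $A$ and $B$ be as in the statement, and let $t\in A\cap B$ have finite order $m$. The groups $A$ and $B$ are perfect, so by Corollary~\ref{c:rigid} the Period Lemma applies. Thus $1/m\in V(\phi)$, and $m$ divides $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $G$ be as in Proposition~\ref{p:group}. If $\phi\colon H\to\DD$ is nontrivial on $G$, then it is injective on $G$ by simplicity. The integer $N$ of Theorem~\ref{t:core} is then divisible by $2^n$ for every $n$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Suppose that $G\le H\le\Diff^r(M)$ with $H$ of type $FP_2$. Let $H_0$ be the subgroup of $H$ which preserves each component of $M$ together with its orientation. It has finite index, so it is of type $FP_2$ and contains the infinite simple group $G$. By Theorem~\ref{t:main}, the group $G$ acts trivially on each circle of $M$. It acts trivially on each interval of $M$ as well, because it is simple and has torsion. So the action of $G$ on $M$ is not faithful, a contradiction.
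\end{proof}

\section{Universal finitely presented groups}

We now prove Theorem~\ref{t:universal}. Let $C_n=\langle R_{2^{-n}}\rangle$. Using Lemma~\ref{l:ring}(3), form the amalgamated product
\[
\Gamma_n=A(K_n)*_{C_n}B(K_n).
\]
The ring $K_n$ is the ring of $S$--integers in the real cyclotomic field $\Q(\lambda_n)$, where $S$ consists of the primes above $2$ and $3$. We use two known facts about a ring $K$ of $S$--integers in a number field. First, $\SL_2(K)$ is finitely presented~\cite{BS}. Second, if $K$ has infinitely many units, then $\SL_2(K)$ is generated by elementary matrices~\cite{Vaserstein,Liehl}. Hence $B(K_n)$, $A(K_n)$ and $\Gamma_n$ are finitely presented.

To make $\Gamma_n$ act faithfully, we use a variant of the Baire category argument in~\cite[Proposition 4.5]{Ghys}.

\begin{lem}\label{l:hnn}
Let $\Gamma\le\Diff_+^\omega(S^1)$ be a countable group containing $C=\langle R_{1/m}\rangle$. Then the HNN extension $\Gamma^*=\langle\Gamma,t\mid[t,C]=1\rangle$ embeds in $\Diff_+^\omega(S^1)$.
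\end{lem}

\begin{proof}
Consider the Banach space of bounded, $1/m$--periodic holomorphic functions $\eta$ on the strip $|\operatorname{Im}\theta|<1$ which are real on $\R$. Let $Z$ be the open subset where $\eta'>-1$ on $\R$. We identify $\eta\in Z$ with the analytic circle diffeomorphism $h=\mathrm{id}+\eta$, which commutes with $C$. Sending $t$ to $h$ defines a homomorphism $w\mapsto w(h)$ on $\Gamma^*$. By Baire's theorem, it suffices to show that the open set $\{h\in Z:w(h)\ne1\}$ is dense for each $w\ne1$.

We use induction on the number $N$ of letters $t^{\pm1}$ in a reduced form of $w$. The case $N=0$ is clear. After conjugating, we may assume that
\[
w=t^{e_N}g_N\cdots t^{e_1}g_1
\]
is cyclically reduced. That is, $g_i\notin C$ whenever $e_i=-e_{i-1}$, with indices taken modulo $N$.

Suppose that $w(h)=1$ throughout a nonempty open set. By induction, this set contains an $h$ such that $v(h)\ne1$ for every nontrivial $v$ with fewer than $N$ letters $t^{\pm1}$. Each of these countably many analytic maps has finitely many fixed points. So there is a point $x$ whose orbit under $\langle\Gamma,h\rangle$ avoids all of these fixed points.

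Applying the letters of $w$ in turn takes $x$ around a closed loop. The $i$th letter $t^{\pm1}$ passes between two points $y_i$ and $h(y_i)$, in one direction or the other. We claim that $y_i\notin Cy_j$ for $i\ne j$. Cut the cyclic word $w$ at the positions of $y_i$ and $y_j$. One of the two pieces, say $v$, has fewer than $N$ letters $t^{\pm1}$. If it has at least one, then $v\notin C$ by Britton's lemma. If it has none, then $v=g_l$ with $e_{l-1}=-1$ and $e_l=1$, and again $v\notin C$. So for $c\in C$, the map $c\,v(h)$ fixes no point in the orbit of $x$. Since $v(h)$ takes one of $y_i,y_j$ to the other, the claim follows.

By the claim, there is a real $1/m$--periodic trigonometric polynomial which vanishes at $y_1,\ldots,y_{N-1}$ but not at $y_N$. Adding a small nonzero multiple of it to $h$ changes only the last step of the loop. The resulting map $h_1$ satisfies $w(h_1)x\ne x$, a contradiction.
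\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:universal}]
Apply Lemma~\ref{l:hnn} with $\Gamma=\langle A(K_n),B(K_n)\rangle$ and $C=C_n$. By Britton's lemma, $A(K_n)$ and $tB(K_n)t^{-1}$ generate a copy of $\Gamma_n$ in $\Gamma^*$. So the finitely presented group $\Gamma_n$ embeds in $\Diff_+^\omega(S^1)$.

Now let $H\le\DD$ have finitely generated second homology, and let $N$ be the integer given by Theorem~\ref{t:core} for the inclusion. If $\Gamma_n$ embeds in $H$, then $2^n$ divides $N$. This can happen for only finitely many $n$.
\end{proof}

\end{document}
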